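\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathcal{S}^{d-1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ASL}{\operatorname{ASL}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{condition}{Condition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Asymptotic formulas for the face numbers of the integer hull\\ of a dilated convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a convex body in $\R^d$. We determine the asymptotic behavior, as $r\to\infty$, of the number of $k$-dimensional faces of the convex hull of the integer points in $rK$. For balls, B\'ar\'any and Larman found the order of magnitude $r^{d(d-1)/(d+1)}$. We prove that the face number divided by this power converges to a positive constant, depending only on $d$ and $k$, times the affine surface area of $K$. This holds for every convex body, without regularity assumptions and without averaging over $r$. The proof magnifies the lattice near a typical boundary point until it becomes a random affine lattice in a paraboloid. The same method gives asymptotic formulas for the missed volume and the mean width if $K$ is smooth, and for the number of vertices of the integer hull of a hyperbola.
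\end{abstract}

\section{Introduction}\label{sec:intro}

Fix an integer $d\ge2$, and let $K\subset\R^d$ be a convex body, that is, a compact convex set with interior points. The \emph{integer hull} of a convex set $C$ is
$$
I(C):=\conv(C\cap\Z^d),
$$
and $f_k$ denotes the number of $k$-dimensional faces of a polyhedron. Clearly $r^{-1}I(rK)$ converges to $K$ as $r\to\infty$. The growth of $f_k(I(rK))$ is a much finer question, whose roots lie in the work of Jarn\'ik (1926) on lattice points on convex curves. The relevant exponent is
$$
\beta:=\frac{d(d-1)}{d+1}.
$$

The known results fall into two groups, depending on whether or not an average is taken. Without averaging, they concern orders of magnitude. The theorem of Andrews (1963) gives $f_0(I(rK))=O(r^\beta)$ for every $K$. Balog and B\'ar\'any (1991) proved that the order $r^{2/3}$ is attained by the disc. B\'ar\'any and Larman (1998) showed that, for the $d$-dimensional ball, every face number lies between two positive multiples of $r^\beta$, and they bounded the missed volume by $O(r^\beta)$. Petrov (2006) proved that the dilates of a fixed strictly convex planar curve contain only $o(r^{2/3})$ lattice points. More recently, Balog and B\'ar\'any (2026) found that the integer hull of the region $xy\ge N$ has of order $N^{1/3}\log N$ vertices.

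With averaging, one constant is known. Balog and Deshouillers (1999) showed for the disc that the mean of $r^{-2/3}f_0(I(rK))$ over long intervals of radii tends to $3.453\ldots$ For a randomly rotated and translated lattice, B\'ar\'any and Matou\v{s}ek (2005) obtained the order of the expected number of vertices, and Hong Ngoc and Reitzner (2021) studied the order of the expected loss of mean width. To the best of our knowledge, it has remained open whether $r^{-\beta}f_k(I(rK))$ converges for the ball, even if $d=2$. For convex hulls of independent uniform points, by contrast, asymptotic formulas involving the affine surface area are classical, see Sch\"utt (1994) and Reitzner (2005).

Our starting point is the method by which Schrempp (2019) obtained the limit law for the diameter of a random sample. Near a boundary point, he stretches the normal direction by the square of the factor used for the tangential directions, in such a way that the points get density of order one. The body then turns into its osculating paraboloid, the sample turns into a Poisson process, and the limit law follows from the continuous mapping theorem. Parabolic scaling is also a standard tool for random polytopes, see Calka, Schreiber and Yukich (2013). We apply this method to a lattice, where the only source of randomness is the choice of the boundary point. The place of the Poisson process is taken by a uniformly distributed affine lattice. To identify it, we observe that sliding the boundary point makes every limit law invariant under the shears that preserve the paraboloid. We then use Ratner's theorem in the way Elkies and McMullen (2004) did in their work on $\sqrt n$ modulo one. Our main result is that
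$$
f_k(I(rK))=\big(c_{d,k}\,\Omega(K)+o(1)\big)\,r^\beta
$$
for all $d$, all $k$ and \emph{every} convex body $K$. Here $\Omega(K)$ is the affine surface area, and $c_{d,k}$ is positive.

Section~\ref{sec:fund} fixes the notation and lists the results that we quote. Section~\ref{sec:main} contains the main result, Theorem~\ref{thm:main}, together with a local version and two corollaries. They are proved in Section~\ref{sec:proof}. Section~\ref{sec:gen1} treats the volume and the mean width. Section~\ref{sec:gen2} treats the hyperbola and ends with some open problems. The planar constant is computed in Section~\ref{sec:app}.

\section{Fundamentals}\label{sec:fund}

Points of $\R^d$ are written as $z=(z_1,\wt z)$ with $\wt z\in\R^{d-1}$, and $e_1$ is the first unit vector. We write $\vol$ for Lebesgue measure in the dimension at hand and $\mathrm{d}\theta$ for the surface measure on the unit sphere $\Sph$. The notation $a\ll b$ means $a\le Cb$, where $C$ may depend on the dimension and on the fixed sets under consideration, but not on running parameters.

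Convergence $B_n\to B$ of closed convex sets is meant in the sense of Kuratowski: every point of $B$ is a limit of points $z_n\in B_n$, and every accumulation point of such a sequence lies in $B$. This convergence is metrizable. It implies that a compact subset of the interior of $B$ eventually lies in the interior of $B_n$.

Let $h_K$ be the support function of a convex body $K$, and put
$$
\varphi_K(p):=h_K(-1,p)=\max_{x\in K}\big(\langle p,\wt x\rangle-x_1\big),\qquad p\in\R^{d-1}.
$$
The subdifferential $\partial\varphi_K(p)$ is the image under $x\mapsto\wt x$ of the face of $K$ with outer normal $(-1,p)$. A facet $G$ with such a normal is called a \emph{lower facet}, and $q_G:=p$ is its \emph{slope}. By Alexandrov's theorem, a finite convex function has a second-order Taylor expansion almost everywhere, and $D^2$ denotes the resulting Hessian. Let $\varrho_K(\theta)$ be the determinant of $D^2h_K(\theta)$ on $\theta^\perp$. The affine surface area is
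$$
\Omega(K):=\int_{\Sph}\varrho_K(\theta)^{d/(d+1)}\dd\theta .
$$
It equals the integral over $\partial K$ of the $(d+1)$-th root of the generalized Gauss curvature, see Hug (1996). In the chart $\theta(p):=(-1,p)/\sqrt{1+|p|^2}$ we have
\begin{equation}\label{eq:chart}
\mathrm{d}\theta=(1+|p|^2)^{-d/2}\dd p,\qquad
\varrho_K(\theta(p))=(1+|p|^2)^{(d+1)/2}\det D^2\varphi_K(p).
\end{equation}

If finite convex functions converge pointwise, they converge locally uniformly. If the limit is differentiable, their subgradients converge locally uniformly to its gradient (Rockafellar 1970, Theorems 10.8 and 24.5). The Monge--Amp\`ere measure of a convex function $\varphi$ is $E\mapsto\vol(\partial\varphi(E))$. These measures converge vaguely when the functions converge locally uniformly (Guti\'errez 2001, Section 1.2).

Let $X=\SL_d(\R)/\SL_d(\Z)$ be the space of lattices of covolume one. Let $Y=\ASL_d(\R)/\ASL_d(\Z)$ be the space of their translates, which we call affine lattices. Their invariant probability measures are $\mu_X$ and $\mu_Y$, and $\pi:Y\to X$ forgets the translation. The map $\pi$ is proper, and $\mu_Y$ is obtained from $\mu_X$ by adding a uniform translation. In particular, $\mu_Y$-almost every affine lattice misses a given Lebesgue null set. We quote five results.

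\begin{enumerate}
\item[(F1)] A $j$-dimensional lattice polytope, $j\ge1$, whose volume relative to the lattice in its affine hull is $v$, has at most $C_jv^{(j-1)/(j+1)}$ faces. This is B\'ar\'any and Larman's (1998) extension of Andrews' theorem.

\item[(F2)] The $\mu_X$-mean of the number of nonzero lattice points in a Borel set equals the volume of that set (Siegel 1945).

\item[(F3)] Put $g_{r,p}\,x:=\big(r^{(d-1)/(d+1)}(x_1-\langle p,\wt x\rangle),\ r^{-1/(d+1)}\wt x\big)$. If $p$ is uniformly distributed on a bounded open set, then $(p,g_{r,p}\Z^d)$ converges in distribution, as $r\to\infty$, to $(p,L)$, where $L$ is independent of $p$ and has law $\mu_X$. This is the equidistribution of expanding horospheres, see Kleinbock and Margulis (1996, Section 2) or Marklof and Str\"ombergsson (2010, Section 5).

\item[(F4)] A nontrivial unipotent one-parameter subgroup of $\SL_d(\R)$ acts ergodically on $(X,\mu_X)$ (Moore 1966). If $U$ is a unipotent one-parameter subgroup of $\ASL_d(\R)$, then every ergodic $U$-invariant probability measure on $Y$ is the $H$-invariant probability measure on a closed orbit of some closed connected subgroup $H\supset U$ (Ratner 1991).

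\item[(F5)] For a convex body $C$ without integer points there is an $a\in\Z^d\setminus\{0\}$ such that $h_C(a)+h_C(-a)$ is at most a constant depending only on $d$. This is Khinchin's flatness theorem, see Kannan and Lov\'asz (1988).
\end{enumerate}

\section{Conditions and main results}\label{sec:main}

Fix $k\in\{0,\ldots,d-1\}$. We count the $k$-faces of a polyhedron by sharing them out among the facets. If $\deg F$ is the number of facets that contain the face $F$, the \emph{weight} of a facet $G$ is
$$
m_k(G):=\sum_{F\ k\text{-face of }G}\frac1{\deg F}.
$$
For a $d$-dimensional polytope the weights add up to $f_k$.

For a closed convex set $B$ and $\Lambda\in Y$, let $Q(B,\Lambda)$ be the closed convex hull of $B\cap\Lambda$. For a positive definite $(d-1)\times(d-1)$ matrix $A$ put
$$
P_A:=\Big\{z\in\R^d:\ \tfrac12\,\wt z^{\top}A^{-1}\wt z\le z_1\Big\},
$$
and write $P$ if $A$ is the identity. The proof of Lemma~\ref{lem:cont} will show that, for almost every $\Lambda$, the lower facets of $Q(P_A,\Lambda)$ are polytopes with well-defined weights. With $\Lambda$ distributed according to $\mu_Y$, we define
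\begin{equation}\label{eq:const}
c_{d,k}:=\E\sum_{G}m_k(G)\,\mathbf 1\big\{q_G\in[0,1)^{d-1}\big\},
\end{equation}
where $G$ runs through the lower facets of $Q(P,\Lambda)$.

\begin{theorem}\label{thm:main}
We have $0<c_{d,k}<\infty$, and every convex body $K\subset\R^d$ satisfies
$$
\lim_{r\to\infty}r^{-\beta}f_k\big(I(rK+b)\big)=c_{d,k}\,\Omega(K),
$$
uniformly in $b\in\R^d$.
\end{theorem}

We derive this from a local statement, which also describes where the faces are. For use in Section~\ref{sec:gen2}, we allow the body to vary.

\begin{condition}\label{cond:1}
The convex bodies $K_n$ converge to a convex body $K$ in the Hausdorff metric. Moreover, $r_n\to\infty$, and $b_n\in\R^d$ is arbitrary.
\end{condition}

We put
$$
\sigma_n:=r_n^{-d/(d+1)},\qquad \Gamma_n:=r_n^{-1}(\Z^d-b_n),\qquad Q_n:=\conv(K_n\cap\Gamma_n).
$$
Thus $Q_n$ is a homothetic copy of $I(r_nK_n+b_n)$, we have $Q_n\to K$, and $r_n^{-\beta}=\sigma_n^{d-1}$. Write $\varphi_n:=\varphi_{K_n}$ and $A(p):=D^2\varphi_K(p)$. At points $p$ where $\varphi_n$ is differentiable, let
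$$
\varphi_{n,p}(q):=\sigma_n^{-2}\big(\varphi_n(p+\sigma_nq)-\varphi_n(p)-\sigma_n\langle\nabla\varphi_n(p),q\rangle\big).
$$

\begin{condition}\label{cond:2}
The set $W\subset\R^{d-1}$ is bounded and open. For almost every $p\in W$ we have $\varphi_{n,p}(q)\to\frac12q^\top A(p)q$ for all $q\in\R^{d-1}$.
\end{condition}

If $K_n=K$ for all $n$, Condition~\ref{cond:2} holds for every bounded open $W$ by Alexandrov's theorem. It also holds if $\varphi_n\to\varphi_K$ in $C^2(W)$.

\begin{theorem}\label{thm:local}
Under Conditions~\ref{cond:1} and~\ref{cond:2}, every continuous $\psi$ with compact support in $W$ satisfies
$$
r_n^{-\beta}\sum_{G}m_k(G)\,\psi(q_G)\ \longrightarrow\ c_{d,k}\int_W\psi(p)\,\big(\det A(p)\big)^{d/(d+1)}\dd p,
$$
where $G$ runs through the lower facets of $Q_n$.
\end{theorem}

Both theorems are proved in Section~\ref{sec:proof}. The first corollary answers the question about balls.

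\begin{corollary}\label{cor:ball}
If $K$ is the unit ball, then $r^{-\beta}f_k(I(rK))$ converges to $c_{d,k}$ times the surface area of $\Sph$. In the plane,
\begin{equation}\label{eq:c2}
c_{2,0}=c_{2,1}=\frac{36}{5\pi^2}\int_0^1\!\!\int_1^2(u^2-s^2)^{-2/3}\dd u\dd s=0.5496\ldots,
\end{equation}
so the integer hull of a disc of radius $r$ has $(3.453\ldots+o(1))\,r^{2/3}$ vertices.
\end{corollary}

The first assertion follows from $\varrho_K=1$, and \eqref{eq:c2} is proved in Section~\ref{sec:app}. The value $2\pi c_{2,0}$ agrees with the average found by Balog and Deshouillers (1999). The second corollary extends the theorem of Petrov (2006) to all dimensions.

\begin{corollary}\label{cor:boundary}
For every convex body $K$, the number of vertices of $I(rK+b)$ on the boundary of $rK+b$ is $o(r^\beta)$, uniformly in $b$. In particular, if $K$ is strictly convex, the boundary of $rK+b$ contains only $o(r^\beta)$ integer points.
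\end{corollary}

\begin{remark}
Since $\Omega$ is invariant under $\SL_d(\R)$, Theorem~\ref{thm:main} holds with the same constants for every lattice of covolume one. By (F1) and dominated convergence, it also gives the asymptotics of the expected face numbers in the randomized model of B\'ar\'any and Matou\v{s}ek (2005).
\end{remark}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:local}}\label{sec:proof}

We assume Conditions~\ref{cond:1} and~\ref{cond:2}. Subsection~\ref{sub:geom} introduces the magnification and a local count of faces, and shows that this count is continuous. Subsection~\ref{sub:lat} identifies the limit of the magnified lattice. Subsection~\ref{sub:ui} allows us to pass from distributions to means, and Subsection~\ref{sub:main} combines the three steps.

\subsection{Geometric considerations}\label{sub:geom}

Let $T_n(z):=(\sigma_n^{-2}z_1,\sigma_n^{-1}\wt z)$. This is the rescaling map of Schrempp (2019) for the sample size $r_n^d$, and $\det T_n=r_n^d$. If $\varphi_n$ is differentiable at $p$, we put
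$$
\Phi_{n,p}(x):=T_n\big(x_1-\langle p,\wt x\rangle+\varphi_n(p),\ \wt x-\nabla\varphi_n(p)\big),\qquad
B_{n,p}:=\Phi_{n,p}(K_n),\qquad \Lambda_{n,p}:=\Phi_{n,p}(\Gamma_n).
$$
The map $\Phi_{n,p}$ sends the point of $K_n$ with normal $(-1,p)$ to the origin. We have $\Lambda_{n,p}\in Y$ and
\begin{equation}\label{eq:linear}
\pi(\Lambda_{n,p})=g_{r_n,p}\Z^d .
\end{equation}
For a symmetric matrix $A$ and $q\in\R^{d-1}$, define $u_{A,q}\in\ASL_d(\R)$ by
$$
u_{A,q}(z):=\big(z_1-\langle q,\wt z\rangle+\tfrac12q^\top Aq,\ \wt z-Aq\big).
$$
These maps are unipotent and satisfy $u_{A,q}u_{A,q'}=u_{A,q+q'}$. If $A$ is positive definite, they preserve $P_A$.

\begin{lemma}\label{lem:osc}
Let $p$ be a point at which the convergence in Condition~\ref{cond:2} holds, and put $A=A(p)$.
\begin{enumerate}
\item[(a)] If $A$ is positive definite, then $B_{n,p}\to P_A$.
\item[(b)] If each $\varphi_n$ is differentiable at $p+\sigma_nq$, then $\Phi_{n,p+\sigma_nq}\circ\Phi_{n,p}^{-1}\to u_{A,q}$.
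\end{enumerate}
\end{lemma}

\begin{proof}
Substitution gives $\max\{\langle q,\wt z\rangle-z_1:z\in B_{n,p}\}=\varphi_{n,p}(q)$. Hence an accumulation point $z$ of points of $B_{n,p}$ satisfies $\langle q,\wt z\rangle-z_1\le\frac12q^\top Aq$ for all $q$, which means $z\in P_A$. A maximizer $z$ has $\wt z\in\partial\varphi_{n,p}(q)$, so the maximizers converge to $(\frac12q^\top Aq,Aq)$. These limits fill $\partial P_A$, whose convex hull is $P_A$. This proves (a).

The map in (b) is
$$
z\mapsto\big(z_1-\langle q,\wt z\rangle+\varphi_{n,p}(q),\ \wt z-\nabla\varphi_{n,p}(q)\big),
$$
and $\nabla\varphi_{n,p}(q)\to Aq$.
\end{proof}

Fix a continuous function $w\ge0$ on $\R^{d-1}$ that has integral one and is supported in the unit ball. Our local count is
$$
\Xi(B,\Lambda):=\sum_Gm_k(G)\,w(q_G),
$$
summed over the lower facets of $Q(B,\Lambda)$. The map $\Phi_{n,p}$ changes the slope $q_G$ into $(q_G-p)/\sigma_n$. Therefore
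\begin{equation}\label{eq:Xin}
\Xi_n(p):=\Xi(B_{n,p},\Lambda_{n,p})=\sum_{G}m_k(G)\,w\Big(\frac{q_G-p}{\sigma_n}\Big),
\end{equation}
where now $G$ runs through the lower facets of $Q_n$.

\begin{lemma}\label{lem:cont}
Let $A$ be positive definite, and let $\Lambda\in Y$ have no point on $\partial P_A$. If $B_n$ are convex bodies with $B_n\to P_A$, and if $\Lambda_n\to\Lambda$, then $\Xi(B_n,\Lambda_n)\to\Xi(P_A,\Lambda)<\infty$. For large $n$, no vertex of a facet contributing to $\Xi(B_n,\Lambda_n)$ lies on $\partial B_n$.
\end{lemma}

\begin{proof}
Write $\Lambda_n=g_n\Lambda$ with affine maps $g_n$ tending to the identity. Applying $g_n^{-1}$ preserves the weights and the convergence $B_n\to P_A$, and it changes slopes in a bounded range by $o(1)$. Put
$$
S_n:=g_n^{-1}(B_n)\cap\Lambda,\qquad S:=P_A\cap\Lambda .
$$
It suffices to show that, for large $n$, the hulls of $S_n$ and $S$ have the same finitely many lower facets with $|q_G|\le2$, with the same weights. To shorten the notation we write $B_n$ for $g_n^{-1}(B_n)$.

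Since $\Lambda$ misses $\partial P_A$, for each bounded set $R$ we eventually have $S_n\cap R=S\cap R$, and these points are interior to $B_n$. Call a compact set $\mathcal N\subset\Sph$ \emph{admissible} if $\theta_1<0$ for all $\theta\in\mathcal N$.

\emph{Step 1. If $\mathcal N$ is admissible, then for large $n$ the two hulls have the same faces with outer normals in $\mathcal N$. These are faces of one fixed polytope with vertices in $S$.}

Fix $s_0\in S$. We claim that, for large $n$ and all $\theta\in\mathcal N$, the caps $\{z\in B_n:\langle\theta,z-s_0\rangle\ge0\}$ lie in a common bounded set $R$. Otherwise, along a subsequence, there are $\theta^{(n)}\to\theta\in\mathcal N$ and points $z^{(n)}$ in the corresponding caps such that $|z^{(n)}|\to\infty$ and $z^{(n)}/|z^{(n)}|\to e$. Then $\langle\theta,e\rangle\ge0$. By convexity, $P_A$ contains the ray from $s_0$ in direction $e$. This forces $e=e_1$, contrary to $\theta_1<0$.

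The same argument applies to the caps of $P_A$. Thus the support functions of both hulls agree on $\mathcal N$ with that of the polytope $\conv(S\cap R)$. Applying this to a slightly larger admissible set shows that the faces agree as well.

\emph{Step 2. For each $v\in S$ there is an admissible set that, for large $n$, contains all outer unit normals of both hulls at $v$.}

For large $t$, the set $P_A$ contains every fundamental cell of $\Lambda$ that meets the unit ball around $v+te_1$. This ball therefore lies in the convex hull of finitely many points of $S$, and these points belong to $S_n$ for large $n$. An outer unit normal $\theta$ at $v$ then satisfies $t\theta_1+1\le0$.

By Step 1, the lower facets with $|q_G|\le2$ eventually coincide, and they have finitely many vertices in total. By Steps 2 and 1, the facets through each of these vertices eventually coincide too. Hence so do the weights.
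\end{proof}

\subsection{Convergence of random affine lattices}\label{sub:lat}

The next lemma is proved by the argument that Elkies and McMullen (2004) used in the plane.

\begin{lemma}\label{lem:rigid}
Let $A$ be positive definite, and let $\nu$ be a probability measure on $Y$ that is invariant under all $u_{A,q}$. If $\nu\circ\pi^{-1}=\mu_X$, then $\nu=\mu_Y$.
\end{lemma}

\begin{proof}
Fix $q\ne0$ and put $U:=\{u_{A,tq}:t\in\R\}$. The linear parts of the elements of $U$ act ergodically on $(X,\mu_X)$ by (F4). Hence almost every $U$-ergodic component of $\nu$ projects to $\mu_X$, and we may assume that $\nu$ is ergodic.

By (F4), $\nu$ is the invariant measure on an orbit of a closed connected group $H\supset U$. The linear parts of the elements of $H$ form a Lie subgroup of $\SL_d(\R)$ having an orbit of full $\mu_X$-measure. This subgroup has full dimension, so it equals $\SL_d(\R)$. Consequently, the translations in the Lie algebra of $H$ form an $\SL_d(\R)$-invariant subspace of $\R^d$, which is $\{0\}$ or $\R^d$.

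In the first case the Lie algebra of $H$ is isomorphic to $\mathfrak{sl}_d(\R)$. Let $H$ act linearly on $\R^{d+1}$, with $\R^d$ identified with $\R^d\times\{1\}$. By complete reducibility, the invariant subspace $\R^d\times\{0\}$ has an invariant complementary line. This line meets $\R^d\times\{1\}$ in a fixed point of $H$. But $u_{A,q}$ has no fixed point, because it translates $\wt z$ by $-Aq\ne0$. So the second case occurs, which gives $H=\ASL_d(\R)$ and $\nu=\mu_Y$.
\end{proof}

Among the points of $W$ at which $A(p)$ exists, let $W_+$ consist of those with $\det A(p)>0$, and $W_0$ of those with $\det A(p)=0$.

\begin{lemma}\label{lem:conv}
Suppose that $\vol(W_+)>0$. Let $p$ be uniformly distributed on $W_+$, and let $\Lambda$ be independent of $p$ with law $\mu_Y$. Then
$$
(p,B_{n,p},\Lambda_{n,p})\overset{\mathcal D}{\longrightarrow}(p,P_{A(p)},\Lambda).
$$
\end{lemma}

\begin{proof}
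First let $p$ be uniform on all of $W$. By \eqref{eq:linear}, (F3) and the properness of $\pi$, the triples $(p,A(p),\Lambda_{n,p})$ are tight. Consider a subsequence that converges in distribution. The law of the first two components does not depend on $n$, so the limit has the form $(p,A(p),\Lambda')$. Let $\nu_p$ be the conditional law of $\Lambda'$ given $p$. By (F3), $\nu_p\circ\pi^{-1}=\mu_X$ for almost every $p$.

Fix $q\in\R^{d-1}$ and continuous, compactly supported functions $\psi$ on $W$ and $f$ on $Y$. A translation of the variable $p$ gives
$$
\int\psi(p)f(\Lambda_{n,p+\sigma_nq})\dd p-\int\psi(p)f(\Lambda_{n,p})\dd p\ \longrightarrow\ 0 .
$$
The function $f$ is uniformly continuous with respect to the group action. Lemma~\ref{lem:osc}(b) therefore shows that
$$
f(\Lambda_{n,p+\sigma_nq})-f(u_{A(p),q}\Lambda_{n,p})\to0
$$
for almost every $p\in W$. The function $(p,A,\Lambda)\mapsto\psi(p)f(u_{A,q}\Lambda)$ is bounded and continuous, so we can pass to the limit and obtain
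$$
\int\psi(p)\int f(u_{A(p),q}\Lambda)\,\nu_p(\mathrm{d}\Lambda)\dd p=\int\psi(p)\int f(\Lambda)\,\nu_p(\mathrm{d}\Lambda)\dd p .
$$
Letting $\psi$, $f$ and $q$ run through countable dense sets, we see that for almost every $p$ the measure $\nu_p$ is invariant under all $u_{A(p),q}$. By Lemma~\ref{lem:rigid}, $\nu_p=\mu_Y$ for almost every $p\in W_+$.

As the law of $p$ is fixed, the indicator of $W_+$ can be approximated in $L^1$ by continuous functions uniformly in $n$. Conditioning on $p\in W_+$ thus preserves the convergence. The conditioned limit does not depend on the subsequence, so the whole conditioned sequence converges. Finally, $B_{n,p}\to P_{A(p)}$ almost surely by Lemma~\ref{lem:osc}(a), and $A\mapsto P_A$ is continuous. The assertion follows from Slutsky's lemma.
\end{proof}

\subsection{Uniform integrability}\label{sub:ui}

Let $W'$ be an open cube with integer vertices that contains all points within distance one of $W$. Let $\mathcal G_n$ be the set of lower facets of $Q_n$ with slope in $W'$. We assume $\sigma_n\le1$, so that only these facets contribute to $\Xi_n$ on $W$. The first estimate in the proof below, which weighs the area of the facets against the number of available normal vectors, goes back to Andrews (1963) and B\'ar\'any and Larman (1998).

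\begin{lemma}\label{lem:ui}
The following assertions hold.
\begin{enumerate}
\item[(a)] $\sigma_n^{d-1}\sum_{G\in\mathcal G_n}m_k(G)\ll1$.
\item[(b)] The functions $\Xi_n$ are uniformly integrable on $W$.
\item[(c)] $\int_{W_0}\Xi_n(p)\dd p\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau:=r_n^{(d-1)/(d+1)}$, so that $r_n^{d-1}=\tau^{d+1}$ and $\sigma_n^{d-1}=\tau^{-d}$. A facet $G\in\mathcal G_n$ has a primitive integer outer normal $(-t_G,t_Gq_G)$ with $t_G\ge1$. Different facets have different normals, so each value $t$ of $t_G$ occurs for $\ll t^{d-1}$ facets.

Let $v_G\ge1/(d-1)!$ be the relative lattice volume of $r_nG+b_n$. The projection of this polytope under $x\mapsto\wt x$ has volume $v_Gt_G$, and these projections do not overlap. Together with (F1), this gives
\begin{equation}\label{eq:basic}
\sum_{G\in\mathcal G_n}v_Gt_G\ll\tau^{d+1},\qquad m_k(G)\ll v_G^{(d-2)/d}\ll v_G .
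\end{equation}

Let $M\ge1$. We bound the total weight of three classes of facets in $\mathcal G_n$. The facets with $t_G\ge M\tau$ have total weight $\ll\tau^d/M$ by \eqref{eq:basic}. By H\"older's inequality, the facets with $t_G<\tau/M$ have total weight
$$
\ll\Big(\sum_Gv_Gt_G\Big)^{(d-2)/d}\Big(\sum_{t<\tau/M}t^{d-1}\,t^{-(d-2)/2}\Big)^{2/d}
\ll\tau^{(d+1)(d-2)/d}\Big(\frac{\tau}{M}\Big)^{(d+2)/d}\le\frac{\tau^d}{M}.
$$
For $M=1$ these two classes exhaust $\mathcal G_n$, which proves (a). The third class consists of the facets with $t_G\ge\tau/M$ and $v_G>M^d$. They satisfy $m_k(G)\ll M^{-2}v_G\le v_Gt_G/(M\tau)$, so their total weight is again $\ll\tau^d/M$.

Call the remaining facets \emph{regular}, and let $\Xi_n^M$ be their contribution to \eqref{eq:Xin}. We have shown that
\begin{equation}\label{eq:irr}
\int_W\big(\Xi_n-\Xi_n^M\big)\dd p\ll\frac1M
\end{equation}
uniformly in $n$ and $M$.

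To prove (b), it is thus enough to treat $\Xi_n^M$ for fixed $M$. Regular facets have weight $\ll M^{d-2}$. Hence $\Xi_n^M\ll M^{d-2}N_n$, where
$$
N_n(p):=\#\big\{(t,\wt a)\in\Z\times\Z^{d-1}:\ \tau/M\le t\le M\tau,\ |\wt a/t-p|\le\sigma_n\big\}.
$$
The lattice dual to $g_{r_n,p}\Z^d$ consists of the points $\big(-t/\tau,\ r_n^{1/(d+1)}(\wt a-tp)\big)$ with $(t,\wt a)\in\Z^d$. Since $r_n^{1/(d+1)}\sigma_n\tau=1$, the number $N_n(p)$ counts the points of this dual lattice in
$$
C_M:=\{(-s,y):1/M\le s\le M,\ |y|\le s\}.
$$
Duality preserves $\mu_X$, and almost every lattice misses $\partial C_M$. So, for $p$ uniform on $W'$, (F3) shows that $N_n(p)$ converges in distribution to the number of points of a $\mu_X$-random lattice in $C_M$. By (F2), this limit has mean $\vol(C_M)$.

On the other hand, let $\omega$ be the volume of the unit ball of $\R^{d-1}$. Periodicity in $p$ gives
$$
\E N_n(p)=\omega\,\sigma_n^{d-1}\sum_{\tau/M\le t\le M\tau}t^{d-1}\ \longrightarrow\ \omega\int_{1/M}^Ms^{d-1}\dd s=\vol(C_M).
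$$
Nonnegative random variables that converge in distribution, and whose means converge to the finite mean of the limit, are uniformly integrable (Billingsley 1999, Theorem 3.6). This proves (b).

For (c), let $\mathfrak m$ and $\mathfrak m_n$ be the Monge--Amp\`ere measures of $\varphi_K$ and $\varphi_{Q_n}$. Then $\mathfrak m_n\to\mathfrak m$ vaguely. Let $p\in W_0$. As $s\to0$, the subgradients of $\varphi_K$ on the ball of radius $s$ around $p$ lie within distance $o(s)$ of the degenerate ellipsoid $\{\nabla\varphi_K(p)+A(p)y:|y|\le s\}$. So this ball has $\mathfrak m$-measure $o(s^{d-1})$. Thus $\mathfrak m$ has density zero at every point of $W_0$, and the differentiation theorem for Radon measures yields $\mathfrak m(W_0)=0$.

We have $\mathfrak m_n(\{q_G\})=\tau^{-(d+1)}v_Gt_G$. By \eqref{eq:basic}, every regular facet therefore satisfies
$$
\sigma_n^{d-1}m_k(G)\ll M\,\mathfrak m_n(\{q_G\}).
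$$
Let $D\subset W_0$ be compact, and let $D_\varepsilon$ be its closed $\varepsilon$-neighborhood. Then
$$
\limsup_{n\to\infty}\int_D\Xi_n^M\dd p\ll M\limsup_{n\to\infty}\mathfrak m_n(D_\varepsilon)\le M\,\mathfrak m(D_\varepsilon),
$$
and the right-hand side tends to $M\mathfrak m(D)=0$ as $\varepsilon\to0$. With \eqref{eq:irr} we obtain $\int_D\Xi_n\dd p\to0$. Since $\vol(W_0\setminus D)$ can be made arbitrarily small, (c) follows from (b).
\end{proof}

\subsection{Main part of the proof}\label{sub:main}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By \eqref{eq:Xin},
$$
\int_W\psi(p)\,\Xi_n(p)\dd p=\sigma_n^{d-1}\sum_{G\in\mathcal G_n}m_k(G)\int\psi(q_G-\sigma_ny)\,w(y)\dd y .
$$
By Lemma~\ref{lem:ui}(a) and the uniform continuity of $\psi$, this differs by $o(1)$ from the left-hand side in the theorem. The integral over $W_0$ tends to zero by Lemma~\ref{lem:ui}(c).

Suppose that $\vol(W_+)>0$, and let $p$ be uniform on $W_+$. Almost every $\Lambda$ misses the boundary of a given paraboloid. Lemmas~\ref{lem:cont} and~\ref{lem:conv} and the continuous mapping theorem therefore give
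$$
\big(p,\Xi_n(p)\big)\overset{\mathcal D}{\longrightarrow}\big(p,\Xi(P_{A(p)},\Lambda)\big).
$$
By Lemma~\ref{lem:ui}(b), the limit is integrable and
\begin{equation}\label{eq:mean}
\int_{W_+}\psi(p)\,\Xi_n(p)\dd p\ \longrightarrow\ \int_{W_+}\psi(p)\,\E\,\Xi(P_{A(p)},\Lambda)\dd p .
\end{equation}

It remains to compute this expectation. For positive definite $A$, consider the measure that assigns to a set of slopes the expected total weight of the lower facets of $Q(P_A,\Lambda)$ with these slopes. The map $u_{A,q}$ preserves $P_A$ and $\mu_Y$, and it translates all slopes by $-q$. So this measure is translation invariant, and it equals $c(A)$ times Lebesgue measure for some $c(A)\in[0,\infty]$. Hence $\E\,\Xi(P_A,\Lambda)=c(A)$. By \eqref{eq:const}, $c(A)=c_{d,k}$ if $A$ is the identity.

The linear map
\begin{equation}\label{eq:norm}
z\mapsto\big(\alpha z_1,\ \alpha^{1/2}A^{-1/2}\wt z\big),\qquad\alpha:=(\det A)^{1/(d+1)},
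\end{equation}
has determinant one and maps $P_A$ onto $P$. It acts on slopes by $q\mapsto\alpha^{1/2}A^{1/2}q$, and this map has determinant $(\det A)^{d/(d+1)}$. Therefore
$$
c(A)=c_{d,k}(\det A)^{d/(d+1)}.
$$
Taking for $K_n=K$ a ball, we see from the integrability of the limit that $c_{d,k}<\infty$. Inserting $c(A)$ into \eqref{eq:mean} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K_n=K$, and let $r_n\to\infty$ and $b_n$ be arbitrary. Choose a continuous partition of unity on $\Sph$ whose members are compactly supported in the $2d$ open coordinate hemispheres. A signed permutation of the coordinates preserves $\Z^d$ and turns any one of these hemispheres into $\{\theta_1<0\}$. So Theorem~\ref{thm:local} applies to each member. By \eqref{eq:chart},
$$
(\det A(p))^{d/(d+1)}\dd p=\varrho_K(\theta)^{d/(d+1)}\dd\theta .
$$
Summing over the partition gives $r_n^{-\beta}f_k(Q_n)\to c_{d,k}\Omega(K)$. The convergence is uniform in $b$ because $b_n$ was arbitrary. Finally, $c_{d,k}>0$ since $f_k(I(rK))\gg r^\beta$ for the ball (B\'ar\'any and Larman 1998).
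\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:boundary}]
Take $k=0$ and $K_n=K$, and keep in the definition of $m_0(G)$ only the vertices on $\partial K$. The resulting local count $\Xi_n'$ is at most $\Xi_n$. Thus it is uniformly integrable, and its integral over $W_0$ tends to zero. On $W_+$ it tends to zero in measure, by Lemma~\ref{lem:conv} and the last assertion of Lemma~\ref{lem:cont}. Hence $\int_W\Xi_n'\dd p\to0$, and the two preceding proofs give the first claim.

If $K$ is strictly convex, every integer point on the boundary of $rK+b$ is an extreme point of this set. It is therefore a vertex of $I(rK+b)$.
\end{proof}

\section{Generalizations 1 -- Volume and mean width}\label{sec:gen1}

Lemma~\ref{lem:conv} does not involve the face numbers, so it applies to other local functionals too. Some condition on $K$ is now necessary, since the integer hull of a cube may miss a volume of order $r^{d-1}$. For a closed convex set $Q$ meeting the ray $[0,\infty)e_1$, put
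$$
\eta'(Q):=\min\{t\ge0:te_1\in Q\},\qquad\eta''(Q):=\inf\{z_1:z\in Q\}.
$$
With $\Lambda$ distributed according to $\mu_Y$, let $c_d':=\E\,\eta'(Q(P,\Lambda))$ and $c_d'':=\E\,\eta''(Q(P,\Lambda))$.

\begin{theorem}\label{thm:vol}
We have $0<c_d''\le c_d'<\infty$. If $K$ has a $C^2$ boundary with positive Gauss curvature, then, uniformly in $b$,
\begin{align*}
r^{-\beta}\vol\big((rK+b)\setminus I(rK+b)\big)&\ \longrightarrow\ c_d'\,\Omega(K),\\
r^{(d-1)/(d+1)}\int_{\Sph}\big(h_{rK+b}-h_{I(rK+b)}\big)\dd\theta&\ \longrightarrow\ c_d''\int_{\Sph}\varrho_K^{-1/(d+1)}\dd\theta .
\end{align*}
\end{theorem}

\begin{proof}
Let $K_n=K$, and assume that the origin is interior to $K$. Let $x(\theta)\in\partial K$ be the point with normal $\theta$, and let $\lambda_n(\theta)$ be the largest $\lambda$ with $\lambda x(\theta)\in Q_n$. Put $\Delta_n:=\sigma_n^{-2}(1-\lambda_n)$. Since $\lambda_n\to1$ uniformly,
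\begin{equation}\label{eq:vol}
\vol(K\setminus Q_n)=\frac1d\int_{\Sph}(1-\lambda_n^d)\,h_K\varrho_K\dd\theta=(1+o(1))\,\sigma_n^2\int_{\Sph}\Delta_nh_K\varrho_K\dd\theta .
\end{equation}
Moreover, $0\le h_K-h_{Q_n}\le\sigma_n^2\Delta_nh_K$.

We first show that $\Delta_n$ is uniformly integrable, using the flatness theorem as B\'ar\'any and Larman (1998) do. Consider the cylinder
$$
Z(\theta,s):=\{a\theta+y:\ |a|\le s^2,\ y\perp\theta,\ |y|\le s\}.
$$
A ball of fixed radius rolls freely inside $K$. Hence there are $C>0$ and $s_0\in(0,1]$ such that $y_s+2Z(\theta,s)\subset K$ for all $\theta$ and all $s\le s_0$, where $y_s:=(1-Cs^2)x(\theta)$.

Suppose that $1-\lambda_n(\theta)>Cs^2$, so that $y_s\notin Q_n$. Then some closed half-space with $y_s$ on its boundary misses $Q_n$. Its intersection with $y_s+2Z(\theta,s)$ contains a translate of $Z(\theta,s)$, and this translate contains no point of $\Gamma_n$. By (F5), there is an $a\in\Z^d\setminus\{0\}$ with
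$$
r_ns^2|\langle a,\theta\rangle|\ll1,\qquad r_ns\,|a-\langle a,\theta\rangle\theta|\ll1 .
$$
Thus $|a|\ll1/(r_ns^2)$, and $\theta$ is within distance $\ll1/(r_ns|a|)$ of $\pm a/|a|$. The set of all such $\theta$ has measure
$$
\ll\sum_{0<|a|\ll1/(r_ns^2)}(r_ns|a|)^{-(d-1)}\ll r_n^{-d}s^{-(d+1)}=(\sigma_n/s)^{d+1}.
$$
For large $n$ we have $1-\lambda_n\le Cs_0^2$ everywhere. So the set $\{\Delta_n>t\}$ has measure $\ll t^{-(d+1)/2}$ for all $t>0$, which gives uniform integrability.

Next we work in a chart, where $A(p)$ is now positive definite for every $p$. The map $\Phi_{n,p}$ sends $x(\theta(p))$ to $0$, and it sends the origin to $(\sigma_n^{-2}\varphi_K(p),-\sigma_n^{-1}\nabla\varphi_K(p))$. The ray from $0$ through the latter point has a direction tending to $e_1$. It enters $Q(B_{n,p},\Lambda_{n,p})$ at a point with first coordinate $\varphi_K(p)\Delta_n(\theta(p))$. Furthermore,
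$$
\eta''\big(Q(B_{n,p},\Lambda_{n,p})\big)=\sqrt{1+|p|^2}\;\sigma_n^{-2}(h_K-h_{Q_n})(\theta(p)).
$$

In the situation of Lemma~\ref{lem:cont}, these two quantities converge to $\eta'(Q)$ and $\eta''(Q)$, where $Q:=Q(P_A,\Lambda)$. For $\eta''$ this follows from Step 1 of that proof. For $\eta'$, note that $Q$ is the epigraph of a finite convex function of $\wt z$, by the argument of Step 2. A point $te_1$ with $t>\eta'(Q)$ is interior to the hull of finitely many points of $P_A\cap\Lambda$, which bounds the upper limit by $\eta'(Q)$. By Step 1, an accumulation point of the entry points lies in every supporting half-space of $Q$, and hence in $Q$. This bounds the lower limit.

By \eqref{eq:norm}, the means of $\eta'(Q)$ and $\eta''(Q)$ are $c_d'$ and $c_d''$ times $(\det A)^{-1/(d+1)}$. By \eqref{eq:chart}, this factor equals $\sqrt{1+|p|^2}\,\varrho_K^{-1/(d+1)}$, and we also have $\varphi_K(p)=\sqrt{1+|p|^2}\,h_K(\theta(p))$. Lemma~\ref{lem:conv}, uniform integrability and a partition of unity now show that $c_d'$ and $c_d''$ are finite and that
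$$
\int\Delta_nh_K\varrho_K\dd\theta\to c_d'\,\Omega(K),\qquad
\sigma_n^{-2}\int(h_K-h_{Q_n})\dd\theta\to c_d''\int\varrho_K^{-1/(d+1)}\dd\theta .
$$
Both limit relations follow from \eqref{eq:vol}, since $r_n^d\sigma_n^2=r_n^\beta$ and $r_n\sigma_n^2=r_n^{-(d-1)/(d+1)}$. Finally, $\eta'\ge\eta''>0$ almost surely for $Q(P,\Lambda)$, because almost surely $0\notin\Lambda$.
\end{proof}

\section{Generalizations 2 -- An unbounded set}\label{sec:gen2}

We now use the freedom to vary the body in Theorem~\ref{thm:local}. Put
$$
H_N:=\{(x,y)\in\R^2:\ x>0,\ xy\ge N\}.
$$
The following result turns the order of magnitude found by Balog and B\'ar\'any (2026) into an asymptotic formula.

\begin{theorem}\label{thm:hyp}
As $N\to\infty$,
$$
f_0\big(I(H_N)\big)=\Big(\frac{2^{1/3}}{3}\,c_{2,0}+o(1)\Big)N^{1/3}\log N .
$$
\end{theorem}

\begin{proof}
By symmetry, $f_0(I(H_N))$ is, up to $O(1)$, twice the number of edges with outer normal $(-s,-1)$, $s\ge1$. For an integer $j\ge1$, let $E(N,j)$ count the edges with $j\le s<j+1$, and put $r:=\frac12N^{1/2}j^{-3/2}$. We claim that
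\begin{equation}\label{eq:Ej}
E(N,j)=(c_{2,0}+o(1))\,r^{2/3}\qquad\text{whenever } j\to\infty\text{ and }r\to\infty .
\end{equation}

In the unimodular coordinates $z_1=jx+y$, $z_2=-x$, the maximum of $pz_2-z_1$ over $H_N$ is $-2\sqrt{N(j+p)}$. The edges in question are the lower facets with slope in $[0,1)$. Translate the boundary point belonging to $p=0$ to the origin, and divide by $r$. The resulting set $H'$ has a support function $\varphi(p)$ with
$$
\varphi(0)=\varphi'(0)=0,\qquad\varphi''(p)=(1+p/j)^{-3/2}.
$$
Along any sequence with $j,r\to\infty$, the bodies $H'\cap\{z_1\le8\}$ converge to $P\cap\{z_1\le8\}$. They satisfy Condition~\ref{cond:2} on $W=(-2,2)$ with $A(p)=1$.

The mesh of the lattice tends to zero. Hence the edges with slope in $[0,1)$ lie in caps of depth $o(1)$, and they are not affected by the truncation. The limit measure in Theorem~\ref{thm:local} has no atoms, so that theorem with $k=1$ gives \eqref{eq:Ej}.

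Given $\varepsilon>0$, we can thus choose $J$ such that the error term $o(1)$ in \eqref{eq:Ej} is at most $\varepsilon$ in absolute value whenever $j\ge J$ and $r\ge J$. This is the range $J\le j\le(2J)^{-2/3}N^{1/3}$. In this range the numbers $r^{2/3}=2^{-2/3}N^{1/3}/j$ add up to
$$
2^{-2/3}N^{1/3}\big(\tfrac13\log N+O_J(1)\big).
$$

It remains to bound the other edges. A vertex with outer normal $(-s,-1)$ minimizes $sx+y$ over the integer points of $H_N$. Comparison with the point $(\lceil\sqrt{N/s}\rceil,\lceil\sqrt{Ns}\rceil)$ gives
$$
sx+y\le2\sqrt{Ns}+s+1.
$$
For $1\le s\le J$, these vertices lie in a square of side $O_J(\sqrt N)$, so there are $O_J(N^{1/3})$ of them by (F1). For $s\ge(2J)^{-2/3}N^{1/3}$, they satisfy $x=O_J(N^{1/3})$, and different vertices have different values of $x$. Both contributions are negligible. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

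Several questions remain open. Our use of Ratner's theorem gives no rate of convergence. We have no explicit expression for $c_{d,k}$ when $d\ge3$, beyond \eqref{eq:const}. Finally, if $\Omega(K)=0$, Theorem~\ref{thm:main} only says that the face numbers are $o(r^\beta)$.

\section{Appendix}\label{sec:app}

\begin{proof}[Proof of \eqref{eq:c2}]
A polygon has as many vertices as edges, so $c_{2,0}=c_{2,1}$ by Theorem~\ref{thm:main}. By \eqref{eq:const}, $c_{2,1}$ is the expected number of edges of $Q(P,\Lambda)$ with slope in $[0,1)$. We sort the edges by their primitive direction vector $e=(tq,t)$, where $t>0$ and $q$ is the slope.

A lattice with this primitive vector has a basis $e$, $(1/t,0)+\xi e$ with $\xi\in[0,1)$. Unfolding the sum over primitive vectors, as in Siegel (1945), turns $\mu_X$ into the measure $(6/\pi^2)\,t\dd t\dd q\dd\xi$. The affine lattice is a union of rows parallel to $e$, at distance $1/t$ in the $z_1$-direction. Since $\xi$ and the translation are uniform, the position of the rows and the offsets of the points in two consecutive rows are independent and uniform.

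A row at height $y$ above the parallel tangent cuts from $P$ a chord that is a translate of $[0,\ell e]$, where $\ell^2=8y/t^2$. Put $\lambda:=8/t^3$. The values of $\ell^2$ have spacing $\lambda$, and hence intensity $1/\lambda$.

A row carries an edge if and only if it has at least two points in $P$ and the next lower row has none. Necessity is clear. For sufficiency, let $z$ and $z+e$ be points of the row in $P$. If the next lower row misses $P$, so do all lower rows. Otherwise its chord lies strictly between two of its consecutive points $z'$ and $z'+e$. By convexity, the part of $P$ below this chord lies in the open strip between the line through $z,z'$ and the line through $z+e,z'+e$. This strip contains no lattice point, so all lower rows miss $P\cap\Lambda$.

The two conditions are independent, and their probabilities are
$$
\int_1^2\mathbf 1\{u^2\le\ell^2\}\dd u\qquad\text{and}\qquad\int_0^1\mathbf 1\{\ell^2-\lambda\le s^2\}\dd s .
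$$
We integrate over $\ell^2$ and use $t\dd t=\frac43\lambda^{-5/3}\dd\lambda$. This gives
$$
c_{2,1}=\frac{6}{\pi^2}\cdot\frac43\int_0^1\!\!\int_1^2\!\!\int_0^\infty\lambda^{-8/3}\big(\lambda-(u^2-s^2)\big)_+\dd\lambda\dd u\dd s .
$$
The inner integral equals $\frac9{10}(u^2-s^2)^{-2/3}$, and \eqref{eq:c2} follows.
\end{proof}

\end{document}
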